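\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\veps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title[A square root logarithmic gain in critical $L^p$ bounds]{A square root logarithmic gain for eigenfunctions at the critical exponent in the absence of conjugate points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that on a closed $d$-dimensional manifold without conjugate points, and in particular on one of nonpositive curvature, normalized Laplace eigenfunctions of frequency $\lambda$ are $\mathcal{O}(\lambda^{1/p_c}(\log\lambda)^{-1/2})$ in $L^{p_c}$, where $p_c=\frac{2(d+1)}{d-1}$. The best gain previously known in either class was $(\log\lambda)^{-1/p_c}$, which is optimal for spectral windows of width $1/\log\lambda$. We pass this threshold by estimating thinner windows, following each geodesic up to its own Ehrenfest time.
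\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

Let $(M,g)$ be a smooth, closed, connected Riemannian manifold of dimension $d\geq2$, and set $P=\sqrt{-\Delta_g}$. By an eigenfunction of frequency $\lambda$ we mean a solution of
\begin{equation}\label{efcn}
Pe_\lambda=\lambda e_\lambda,\qquad \|e_\lambda\|_{L^2(M)}=1.
\end{equation}
The growth of $\|e_\lambda\|_{L^p}$ as $\lambda\to\infty$ is usually studied through the spectral projectors $\one_{[\lambda,\lambda+h]}(P)$. For windows of unit width, Sogge \cite{So88} proved that on every $(M,g)$,
\begin{gather}
\|\one_{[\lambda,\lambda+1]}(P)\|_{L^2(M)\to L^p(M)}\lesssim(1+\lambda)^{\delta(p,d)},\qquad\lambda\geq0,\label{sogge}\\
\delta(p,d)=\begin{cases}\frac{d-1}2-\frac dp,&p_c\leq p\leq\infty,\\[2pt] \frac{d-1}2\big(\frac12-\frac1p\big),&2\leq p\leq p_c,\end{cases}
\qquad p_c:=\frac{2(d+1)}{d-1}.\notag
\end{gather}
The case $p=p_c$, where $\delta(p_c,d)=1/p_c$, implies all the others. It is also the hardest to improve, since on the sphere it is saturated both by functions concentrating at a point and by functions concentrating along a geodesic.

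Under geometric hypotheses, one looks for bounds of the form
\begin{equation}\label{loggain}
\|\one_{[\lambda,\lambda+(\log\lambda)^{-1}]}(P)\|_{L^2(M)\to L^p(M)}\lesssim_p\frac{\lambda^{\delta(p,d)}}{(\log\lambda)^{\sigma}}.
\end{equation}
Suppose first that the sectional curvatures are nonpositive. Then \eqref{loggain} holds with $\sigma=\frac12$ for $p=\infty$ by B\'erard \cite{Be77}, and for $p_c<p<\infty$ by Hassell and Tacy \cite{HT15}. Bonthonneau \cite{Bo17} extended both results to manifolds without conjugate points. For $2<p<p_c$, positive values of $\sigma$ were found by Blair and Sogge \cite{BS17}, \cite{BS18}.

At $p=p_c$, Sogge \cite{So17} gained a power of $\log\log\lambda$, and Blair and Sogge \cite{BS19} were the first to prove \eqref{loggain} with some $\sigma>0$. Their exponent is $\frac1{72}$ when $d=2$ and $\frac4{3(d+1)^3}$ when $d\geq4$. It was raised by Blair, Huang and Sogge \cite{BHS}. Huang and Sogge \cite{HS25} then reached $\sigma=1/p_c$ for nonpositive curvature, and $\sigma=\frac12$ for strictly negative curvature. Very recently, Zhang \cite{Zh26} obtained $\sigma=1/p_c$ on all manifolds without conjugate points, and $\sigma=\frac12$ when the geodesic flow is Anosov.

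The exponent $1/p_c$ in \eqref{loggain} is sharp on flat manifolds. To improve the bound for eigenfunctions in these classes by way of spectral projectors, one must therefore use windows thinner than $1/\log\lambda$. This requires propagation beyond the logarithmic times used in the results just cited. Our main theorem treats such windows with no additional hypothesis.

\begin{theorem}\label{T:main}
Suppose $(M,g)$ has no conjugate points. Then for all $\lambda\geq2$ and $0<h\leq1$,
\begin{equation}\label{mainbound}
\|\one_{[\lambda,\lambda+h]}(P)\|_{L^2(M)\to L^{p_c}(M)}\lesssim\lambda^{1/p_c}\Big(h^{1/p_c}+(\log\lambda)^{-1/2}\Big).
\end{equation}
In particular, every eigenfunction \eqref{efcn} with $\lambda\geq 2$ satisfies
\begin{equation}\label{mainefcn}
\|e_\lambda\|_{L^{p_c}(M)}\lesssim\frac{\lambda^{1/p_c}}{\sqrt{\log\lambda}}.
\end{equation}
\end{theorem}

\begin{remark}\label{R:compare}
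The choice $h=1/\log\lambda$ gives back the bounds with $\sigma=1/p_c$ from \cite{HS25} and \cite{Zh26}. For eigenfunctions, \eqref{mainefcn} improves them by the factor $(\log\lambda)^{-1/(d+1)}$. Thus the exponent rises from $\frac16$ to $\frac12$ when $d=2$, and from $\frac14$ to $\frac12$ when $d=3$. To our knowledge this is new already in nonpositive curvature, for example on surfaces of higher genus which contain a flat cylinder.

On the standard torus, \eqref{mainbound} is sharp for every $h\geq(\log\lambda)^{-p_c/2}$. We do not claim that \eqref{mainefcn} is sharp. However, it implies B\'erard's $L^\infty$ bound, and any improvement of \eqref{mainefcn} on a given manifold would improve B\'erard's bound there. See \S\ref{S:other}.
\end{remark}

The following heuristic motivates the proof. Consider a closed geodesic of length about 1 with a small Lyapunov exponent $\kappa$. A beam along it disperses at the Euclidean rate until time $1/\kappa$, and exponentially afterwards. A $TT^*$ argument over times up to $T$ should then bound the square of its $L^{p_c}$ norm by
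\[
\lambda^{2/p_c}\,T^{-1}\min(T,1/\kappa)^{1-2/p_c}.
\]
If $T\approx\log\lambda$ for every geodesic, the worst case is $\kappa\lesssim1/\log\lambda$, and it produces $\sigma=1/p_c$. But a weakly unstable beam can be followed for the longer time $T\approx\kappa^{-1}\log\lambda$, and then the expression above becomes $\lambda^{2/p_c}\kappa^{2/p_c}/\log\lambda$. The extra time more than compensates for the weak dispersion.

A general geodesic is not closed, and it may cross flat and curved regions in an irregular way. The key point, Lemma \ref{L:return}, is that if a geodesic nearly closes up before its Ehrenfest time, then Jacobi fields grow at a uniform exponential rate on all of its long subsegments. Geodesics which do not nearly close up are handled by a fractional integration inequality.

Lemma \ref{L:return} and the summation in \S\ref{SS:summation} are the new ingredients, and the others have precedents. The splitting by height comes from \cite{So17}, \cite{BS19}, and we treat large values as in \cite{BHS}. The $TT^*$ argument for $\ell^pL^p$ norms of microlocal pieces is that of \cite{HS25}. The use of fractional integration in place of pointwise growth of Jacobi fields is due to Zhang \cite{Zh26}. Ehrenfest times depending on the trajectory were used for other purposes by Rivi\`ere \cite{Ri10} and by Dyatlov, Jin and Nonnenmacher \cite{DJN22}, and the distinction between looping and nonlooping tubes is central to the work of Canzani and Galkowski \cite{CG23}. Finally, Blair \cite{Bl26} goes beyond logarithmic times for Kakeya--Nikodym averages, assuming uniform subexponential growth of the flow on an invariant set.

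\subsection*{Outline of the work}
In \S\ref{S:kernel} we recall the local theory, define the local Ehrenfest time, and bound microlocalized propagators up to that time. In \S\ref{S:proof} we sum these bounds along geodesics and deduce Theorem \ref{T:main} from a local inequality, Theorem \ref{T:local}. That inequality is proved in \S\ref{S:decoupling}. The last section discusses sharpness and other exponents.

\subsection*{Scales and error terms}
We may assume that $\lambda$ is large and, after rescaling $g$, that the injectivity radius is at least 10. Since $p_c\leq6$ and the left side of \eqref{mainbound} is monotone in $h$, we may also assume
\begin{equation}\label{hrange}
(\log\lambda)^{-3}\leq h\leq1.
\end{equation}
For a small $\veps>0$ depending only on $d$, we set
\[
\theta:=\lambda^{-\veps},\qquad\Lambda:=\theta^{-\veps}=\lambda^{\veps^2}.
\]
The letters $m,m_j$ denote exponents which may change from line to line but never depend on $\veps$. Hence we can assume $\Lambda^m\leq\theta^{-1/100}$ for each $m$ that occurs. A function is \emph{tame} if its derivatives of order $j$ are $\mathcal{O}(\theta^{-m_j})$ for each $j\geq0$. An error is \emph{negligible} if, for any prescribed $N$, it is $\mathcal{O}(\lambda^{-N})$ once expansions are taken to high enough order and $\veps$ is small enough in terms of $N$ and $d$. Only finitely many values of $N$, depending on $d$, are used, and $\veps$ is fixed last.

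\begin{notation}
Implicit constants in $\lesssim$, $\approx$ and $\mathcal{O}(\cdot)$ may depend on $(M,g)$, $\veps$ and fixed cutoff functions, but not on $\lambda$ or $h$. We put $n=d-1$. In \S\S\ref{S:kernel}--\ref{S:decoupling} we write $p$ for $p_c$ and $p'$ for its conjugate, so that
\[
\frac2p=\frac n{d+1},\qquad1-\frac2p=\frac2{p'}-1=\frac2{d+1},\qquad\frac p2-1=\frac2n.
\]
Riemannian distance on $M$ is denoted by $\Theta_g$. The cosphere bundle $S^*M$ carries the Sasaki metric, with distance $\dist$, and $\chi_t$ is the geodesic flow on it. Some letters are reused in separate proofs.
\end{notation}

\section{Review of the local theory and kernel bounds for microlocalized modes}\label{S:kernel}

\subsection{Review of the local theory}\label{SS:review}
Besides \eqref{sogge}, we quote two facts valid on every closed manifold. The first is Sogge's estimate on small balls \cite{So16}, \cite{So17}:
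\begin{equation}\label{localL2}
\|\one_{[\lambda,\lambda+1]}(P)\|_{L^2(M)\to L^2(B(x,r))}\lesssim r^{1/2},\qquad\lambda^{-1}\leq r\leq1.
\end{equation}
The second is \cite[Lemma 5.1.3]{SoBook}. If $r_0\in(0,\frac14)$ is small enough, there is $r_1\in(0,\frac14)$ such that for each $\varrho\in\mathcal{S}(\RR)$ with $\supp\widehat\varrho\subset(r_0/2,r_0)$, the kernel of $\varrho(\lambda-P)$ equals
\begin{equation}\label{localkernel}
\lambda^{n/2}e^{i\lambda\Theta_g(x,y)}a(x,y)
\end{equation}
up to an error which is $\mathcal{O}(\lambda^{-N})$ for all $N$. Here $a=a_\lambda$ is bounded in $C^\infty(M\times M)$ and is supported where $r_1\leq\Theta_g\leq\frac14$.

Fix $0\leq\eta\in\mathcal{S}(\RR)$ with $\eta\geq1$ on $[-1,1]$ and $\supp\widehat\eta\subset(-r_0/4,r_0/4)$. Define
\[
H:=\frac{P^2-\lambda^2}{2\lambda},\qquad U_t:=e^{-itH}\eta(\lambda-P),\qquad t_0:=\frac{3r_0}4.
\]
Then $U_{t_0}$ also has a kernel of the form \eqref{localkernel}, up to negligible error. Indeed, with $s=\lambda-P$ we have $U_{t_0}=e^{it_0s}e^{-it_0s^2/(2\lambda)}\eta(s)$. Expanding the middle factor to order $N$ gives constant multiples of $\lambda^{-j}e^{it_0s}s^{2j}\eta(s)$, to which the quoted lemma applies. The remainder has a kernel of size $\mathcal{O}(\lambda^{n-N})$, by the $L^\infty$ case of \eqref{sogge}.

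In this section and the next, $u$ denotes a function with spectrum in $[\lambda,\lambda+h]$ and $\|u\|_{L^2}=1$. If $T$ is an integer with $1\leq T\leq1/h$, then $0\leq H\leq2/T$ on this window. The Fej\'er kernel $T^{-1}\sum_{|k|<T}(1-|k|/T)e^{-iks}$ is nonnegative, and it is $\gtrsim1$ for $|s|\leq2/T$. Since $U_{-k}=U_k^*$, it follows that for $F\in L^2(M)$,
\begin{equation}\label{fejer}
|\langle u,F\rangle|^2\leq\|\one_{[\lambda,\lambda+h]}(P)F\|_{L^2}^2\lesssim\frac1T\sum_{k=0}^{T-1}|\langle U_kF,F\rangle|.
\end{equation}
The term $k=0$ will be controlled by the following consequence of \eqref{sogge}:
\begin{equation}\label{Uzero}
\|U_0\|_{L^{p'}\to L^p}\lesssim\lambda^{2/p}.
\end{equation}

\subsubsection{The microlocal decomposition}
Identify a geodesic ball of radius 3 with a ball in $\RR^d$ by normal coordinates, and let $\Omega$ be the concentric open ball of radius 1. By a partition of unity, it is enough to estimate $\psi u$, where $\psi\in C_c^\infty(\Omega)$ and $0\leq\psi\leq1$.

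Take $0\leq\beta\in C_c^\infty((-1,1)^d)$ whose integer translates sum to 1, and set
\[
\beta_\nu(\xi):=\beta\Big(\frac{\lambda^{-1}\xi-\nu}\theta\Big),\qquad Q_\nu f:=\beta_\nu(D)(\psi f).
\]
Here $\nu$ ranges over $\mathcal{N}:=\{\nu\in\theta\ZZ^d:C^{-1}\leq|\nu|\leq C\}$, which has $\mathcal{O}(\theta^{-d})$ elements. Explicitly,
\begin{equation}\label{convolution}
\beta_\nu(D)F(x)=\int e^{i\nu\cdot w/\theta}\check\beta(w)F\Big(x-\frac w{\lambda\theta}\Big)\,dw.
\end{equation}
Smooth compactly supported functions of $\lambda^{-2}P^2$ are semiclassical pseudodifferential operators \cite[Ch.~14]{Zw12}. So if $C$ is large, then for normalized $f$ with spectrum in $[\lambda/2,2\lambda]$,
\begin{equation}\label{resolution}
\psi f-\sum_{\nu\in\mathcal{N}}Q_\nu f\quad\text{is negligible in }L^\infty(\RR^d).
\end{equation}

Let $X:=\Omega\times\mathcal{N}$, with the product of Lebesgue and counting measure. For $z=(x,\nu)\in X$ put
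\[
Qf(z):=Q_\nu f(x),\qquad\rho_z:=(x,\nu/|\nu|_{g(x)})\in S^*M.
\]
Plancherel's theorem, \eqref{convolution} and interpolation give
\begin{equation}\label{Qbounded}
\|Q\|_{L^q(M)\to L^q(X)}\lesssim1,\qquad2\leq q\leq\infty.
\end{equation}

\begin{lemma}\label{L:direction}
Let $x\in\RR^d$ and $\|F\|_{L^\infty(\RR^d)}\lesssim1$. Suppose that $F=e^{i\lambda\varphi}b$ on the ball of radius $\lambda^{-1/2}$ about $x$, where $\varphi$ is real and $\varphi,b$ are tame on that ball. If $|d\varphi(x)-\nu|\geq\sqrt d\,\theta$, then $\beta_\nu(D)F(x)$ is negligible.
\end{lemma}

\begin{proof}
The region $|w|>\lambda^{1/4}$ contributes a negligible amount to \eqref{convolution}. On its complement, write $F(x-w/(\lambda\theta))=e^{-id\varphi(x)\cdot w/\theta}G(w)$. The derivatives of $G$ of order $j$ are $\mathcal{O}(\lambda^{-j/2}\theta^{-m_j})$ there. Up to negligible error, we may therefore replace $G$ by a Taylor polynomial at 0 and integrate over all of $\RR^d$. The result is a combination of derivatives of $\beta$ at $(d\varphi(x)-\nu)/\theta$, and these vanish.
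\end{proof}

\subsection{Analysis of the geodesic flow}\label{SS:flow}
In suitable orthonormal frames, $d\chi_t(\rho)$ is the direct sum of the identity in the flow direction and a symplectic matrix. Hence, for some $C_0\geq1$,
\begin{equation}\label{crude}
1\leq\|d\chi_t(\rho)\|=\|d\chi_t(\rho)^{-1}\|\leq e^{C_0|t|}.
\end{equation}
We define the (truncated) \emph{local Ehrenfest time} of $\rho\in S^*M$ by
\begin{equation}\label{Edef}
E(\rho):=\max\big\{t\in[0,(\log\lambda)^4]:\|d\chi_s(\rho)\|\leq\Lambda\text{ for all }|s|\leq t\big\}.
\end{equation}
This is an upper semicontinuous function, and $E(\rho)\geq C_0^{-1}\log\Lambda\approx\log\lambda$.

\begin{lemma}\label{L:flow}
Let $|s|,|t|\leq E(\rho)$. For $\rho'$ in the ball of radius $\Lambda^{-10}$ about $\chi_s\rho$, we have $\|d\chi_{t-s}(\rho')\|\leq2\Lambda^2$. Moreover, the derivatives of order $j$ of $(t,\rho')\mapsto\chi_{t-s}(\rho')$, taken in a fixed finite atlas, are $\mathcal{O}(\Lambda^{m_j})$ there.
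\end{lemma}

\begin{proof}
Let $V$ be the generator of the flow, and let $W_j(t)=\nabla^{j-1}d\chi_{t-s}$ be the iterated covariant differential at $\rho'$. Differentiating the flow equation gives, for $j\geq2$,
\[
D_tW_j=(\nabla V)W_j+F_j,\qquad W_j(s)=0.
\]
Here $F_j$ is a polynomial in $W_1,\dots,W_{j-1}$ with bounded coefficients, and $F_2$ is quadratic.

Suppose that $\|W_1(t)\|\leq2\Lambda^2$ for all $|t|\leq E(\rho)$. By \eqref{crude}, the solution operator of the homogeneous equation between any two such times has norm at most $4\Lambda^4$. Duhamel's formula and induction then give $\|W_j\|\lesssim\Lambda^{m_j}$, and in particular $\|W_2\|\lesssim E(\rho)\Lambda^8\leq\Lambda^9$.

At $\rho'=\chi_s\rho$ we have $\|W_1\|\leq\Lambda^2$. Move from this point along a geodesic of $S^*M$ of length $\Lambda^{-10}$. As long as the supposition holds, the bound on $W_2$ improves it to $\|W_1\|\leq\Lambda^2+\mathcal{O}(\Lambda^{-1})$. By continuity it holds on the whole ball. Derivatives in $t$ are obtained from the flow equation.
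\end{proof}

For the rest of this section and in \S\ref{S:proof}, $M$ has no conjugate points. Given $\rho$, use a parallel orthonormal frame to identify normal Jacobi fields along its geodesic with $\RR^n$-valued functions. Let $t\mapsto Y(t,s)$ be the matrix solution of the Jacobi equation with $Y(s,s)=0$ and $\partial_tY(s,s)=I$. It is invertible for $t\neq s$, and constancy of the Wronskian gives $Y(t,s)=-Y(s,t)^{\mathsf T}$. Set
\[
J(\rho,t):=|\det Y(t,0)|,\qquad\text{so that}\qquad J(\chi_s\rho,t-s)=|\det Y(t,s)|.
\]
Thus $J$ is the volume density in polar coordinates. We use two known bounds, which hold uniformly in $\rho$ when $|t-s|\geq r_1/2$:
\begin{equation}\label{riccati}
\|\partial_tY(t,s)\,Y(t,s)^{-1}\|\lesssim1,\qquad\|Y(t,s)^{-1}\|\lesssim1.
\end{equation}
The first is the Riccati estimate of Green and Eberlein \cite[Lemma 2.8]{Eb73}, and the second is proved in \cite{Bo17}. By the symmetry of $Y$, the first also gives $\|Y^{-1}\partial_sY\|\lesssim1$.

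\begin{lemma}\label{L:jacobi}
The following hold uniformly for $\rho\in S^*M$ and $t\geq r_1/2$.
\begin{enumerate}
\item[(a)] $1\leq\|d\chi_t(\rho)\|\lesssim J(\rho,t)\leq\|d\chi_t(\rho)\|^n$.
\item[(b)] $\log J(\chi_s\rho,t)$ is a Lipschitz function of $(s,t)\in\RR\times[r_1/2,\infty)$.
\item[(c)] If $|s|,|s+t|\leq E(\rho)$ and $\dist(\rho',\chi_s\rho)\leq\theta^{1/8}$, then $J(\rho',t)\approx J(\chi_s\rho,t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The normal Jacobi field with data $(v,w)$ at time 0 is $Y(\cdot,0)w-\partial_sY(\cdot,0)v$. For unit data, \eqref{riccati} and Gronwall's inequality show that it is $\mathcal{O}(\|Y(t,0)\|)$ on $[t,t+1]$. The same bound holds for its second derivative by the Jacobi equation, and hence for its first derivative. Therefore
\[
\|d\chi_t(\rho)\|\lesssim\|Y(t,0)\|\leq\|Y(t,0)^{-1}\|^{n-1}J(\rho,t)\lesssim J(\rho,t).
\]
The last inequality in (a) holds because $Y(t,0)$ is a block of $d\chi_t(\rho)$.

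Part (b) follows by taking traces of $\partial_tY\,Y^{-1}$ and $Y^{-1}\partial_sY$. For (c), note that $J(\rho',t)^2$ is a polynomial in the entries of $d\chi_t(\rho')$ whose coefficients are smooth functions of $\rho'$ and $\chi_t\rho'$. By Lemma \ref{L:flow} it differs from $J(\chi_s\rho,t)^2$ by $\mathcal{O}(\Lambda^m\theta^{1/8})=o(1)$, while $J\gtrsim1$ by (a).
\end{proof}

\subsection{Kernel bounds up to the local Ehrenfest time}\label{SS:kernel}
Write $Qf(z)=\langle f,\phi_z\rangle_{L^2(M)}$. By \eqref{convolution}, $\|\phi_z\|_{L^2}\lesssim\lambda^{d/2}$. The kernel of $QU_kQ^*$ on $X\times X$ is
\[
K_k(z,z'):=\langle U_k\phi_{z'},\phi_z\rangle.
\]

\begin{theorem}\label{T:kernel}
Let $z,z'\in X$ and $1\leq k\leq E(\rho_{z'})/2$. Then
\begin{equation}\label{kernelbound}
|K_k(z,z')|\lesssim\lambda^{n/2}J(\rho_{z'},k)^{-1/2}.
\end{equation}
Moreover, $K_k(z,z')$ is negligible unless
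\begin{equation}\label{kernelsupport}
\dist(\rho_z,\chi_t\rho_{z'})\leq\theta^{1/2}\quad\text{for some }t\in[k-1,k+1].
\end{equation}
\end{theorem}

\begin{corollary}\label{C:kernel}
If $1\leq k\leq(2C_0)^{-1}\log\Lambda$, then $\|\psi U_k\psi\|_{L^1\to L^\infty}\lesssim\lambda^{n/2}\theta^{-2d}$.
\end{corollary}

\begin{proof}[Proof of Corollary \ref{C:kernel}]
Expand the kernel of $U_k$ in eigenfunctions. Frequencies outside $[\lambda/2,2\lambda]$ contribute a negligible amount. So by \eqref{resolution}, the kernel of $\psi U_k\psi$ equals $\sum_{\nu,\nu'}K_k((x,\nu),(x',\nu'))$ on $\Omega\times\Omega$, up to negligible error. Now use \eqref{kernelbound} and $J\gtrsim1$.
\end{proof}

In Theorem \ref{T:kernel}, $k$ may be much larger than $\log\lambda$, and a ball of radius $k$ in the universal cover may contain superpolynomially many fundamental domains. For this reason we do not sum a parametrix over deck transformations. We construct one approximate solution near one geodesic and estimate the error in $L^2(M)$.

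\begin{proof}[Proof of Theorem \ref{T:kernel}]
Write $z=(x,\nu)$, $z'=(x',\nu')$ and $\rho_{z'}=(x',\omega')$. Let $(r,\omega)\in(0,\infty)\times S^*_{x'}M$ be polar coordinates on the universal cover, centered at a lift of $x'$.

\emph{Step 1: the initial state.} Put $x'_w=x'-w/(\lambda\theta)$. By \eqref{localkernel} and \eqref{convolution}, $U_{t_0}\phi_{z'}(y)$ equals $\lambda^{n/2}e^{i\lambda\Theta_g(y,x')}b(y)$ up to negligible error, where
\[
b(y)=\int_{|w|\leq\lambda^{1/4}}e^{-i\nu'\cdot w/\theta}\,\overline{\check\beta(w)}\,e^{i\lambda(\Theta_g(y,x'_w)-\Theta_g(y,x'))}a(y,x'_w)\psi(x'_w)\,dw.
\]
All $y$-derivatives of $\lambda(\Theta_g(y,x'_w)-\Theta_g(y,x'))$ are $\mathcal{O}(|w|/\theta)$. Hence $b$ is bounded and tame.

Apply Lemma \ref{L:direction} at $x'$ to $e^{-i\lambda\Theta_g(y,\cdot)}\overline{a(y,\cdot)}\psi$. If $y$ has polar coordinates $(r,\omega)$, then $-d_{x'}\Theta_g(y,x')=\omega$. So $b(y)$ is negligible unless $|\omega-\nu'|\lesssim\theta$, which forces $|\omega-\omega'|\lesssim\theta$. After inserting a tame cutoff, we may assume that $b$ is supported where
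\[
2r_1/3\leq r\leq1/3,\qquad|\omega-\omega'|\lesssim\theta.
\]

\emph{Step 2: propagation.} Consider the region
\[
\mathcal{C}=\{r_1/2\leq r\leq k+1,\ |\omega-\omega'|\leq\theta^{2/3}\}.
\]
On $\mathcal{C}$, the polar coordinate map into $M$ is tame by Lemma \ref{L:flow}, and its differential has a bounded inverse by \eqref{riccati}. Hence its local inverses are tame. So are the metric coefficients $g_{ij}$, $g^{ij}$ in polar coordinates, and the functions $J^{\pm1/2}$, where $J=J((x',\omega),r)$. Thus $\mathcal{L}:=J^{1/2}\Delta_gJ^{-1/2}$ has tame coefficients on $\mathcal{C}$.

Since $\Delta_gr=\partial_rJ/J$, every smooth $\tilde b(t,r,\omega)$ satisfies
\[
(i\partial_t-H)\big(e^{i\lambda r}J^{-1/2}\tilde b\big)=e^{i\lambda r}J^{-1/2}\Big(i(\partial_t+\partial_r)\tilde b+\frac1{2\lambda}\mathcal{L}\tilde b\Big).
\]
For $0\leq t\leq k-t_0$, take $\tilde b=\sum_{j=0}^{N-1}\lambda^{-j}b_j$, where
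\begin{align*}
b_0(t,r,\omega)&=(J^{1/2}b)(r-t,\omega),\\
b_{j+1}(t,r,\omega)&=\frac i2\int_0^t(\mathcal{L}b_j)(s,r-t+s,\omega)\,ds.
\end{align*}
Each $b_j$ is tame, because $k\leq(\log\lambda)^4$. It is supported where $2r_1/3\leq r-t\leq1/3$ and $|\omega-\omega'|\lesssim\theta$. Also $|b_0|\lesssim1$, and therefore $|\tilde b|\lesssim1$.

For fixed $t$, this support has diameter at most $\frac13+\mathcal{O}(\Lambda^2\theta)<1$ in the cover. The covering map is therefore injective on its unit neighborhood, and $v(t):=e^{i\lambda r}J^{-1/2}\tilde b(t)$ descends to a smooth function on $M$. It satisfies $v(0)=e^{i\lambda r}b$ and
\[
(i\partial_t-H)v=\tfrac12\lambda^{-N}e^{i\lambda r}J^{-1/2}\mathcal{L}b_{N-1}.
\]
By Duhamel's formula and the unitarity of $e^{-itH}$ on $L^2(M)$, the difference $U_k\phi_{z'}-\lambda^{n/2}v(k-t_0)$ is negligible in $L^2(M)$. Consequently, up to negligible error,
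\begin{equation}\label{Kapprox}
K_k(z,z')=\lambda^{n/2}Q_\nu\big(v(k-t_0)\big)(x).
\end{equation}

\emph{Step 3: conclusion.} On the support of $v(k-t_0)$ we have $|r-k|\leq\frac13$, so $J\approx J(\rho_{z'},k)$ by Lemma \ref{L:jacobi}(b),(c). Now \eqref{kernelbound} follows from \eqref{Kapprox} and the $L^\infty$ case of \eqref{Qbounded}. The error is absorbed because $J(\rho_{z'},k)\leq\Lambda^n$.

By \eqref{convolution}, the right side of \eqref{Kapprox} is negligible unless the ball of radius $\lambda^{-1/2}$ about $x$ meets the support of $v(k-t_0)$. If it does, this ball lifts into $\mathcal{C}$, and $x$ has coordinates $(r,\omega)$ with $|r-k|\leq1$. By Lemma \ref{L:direction}, the right side is still negligible unless $|dr(x)-\nu|\lesssim\theta$. Since $(x,dr(x))=\chi_r(x',\omega)$, Lemma \ref{L:flow} then gives $\dist(\rho_z,\chi_r\rho_{z'})\lesssim\theta+\Lambda^2\theta^{2/3}$. This implies \eqref{kernelsupport}.
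\end{proof}

\section{The proof by summation along geodesics}\label{S:proof}

Our main global estimate is the following.

\begin{theorem}\label{T:global}
Suppose $M$ has no conjugate points, $h$ satisfies \eqref{hrange}, and $u$ is normalized with spectrum in $[\lambda,\lambda+h]$. Then
\[
\|Qu\|_{L^p(X)}=\Big(\sum_{\nu\in\mathcal{N}}\|Q_\nu u\|_{L^p(\Omega)}^p\Big)^{1/p}\lesssim\lambda^{1/p}\Big(h^{1/p}+(\log\lambda)^{-1/2}\Big).
\]
\end{theorem}

We prove it in \S\ref{SS:summation} after two lemmas, and deduce Theorem \ref{T:main} in \S\ref{SS:final}.

\subsection{Two lemmas on the growth of Jacobi fields}
In nonpositive curvature $J(\rho,t)\geq t^n$, and the first lemma reduces to the discrete Hardy--Littlewood--Sobolev inequality. That fractional integration remains available without conjugate points was observed in \cite{Zh26}. We prove the version that we need.

\begin{lemma}\label{L:HLS}
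For every $\rho\in S^*M$ and every finitely supported nonnegative sequence $(a_j)_{j\in\ZZ}$,
\[
\sum_{j<l}J(\chi_j\rho,l-j)^{-\frac1{d+1}}a_ja_l\lesssim\Big(\sum_ja_j^{p'}\Big)^{2/p'}.
\]
\end{lemma}

\begin{proof}
Choose $s_0$ strictly to the left of the support of the sequence, and let $Z(t)=Y(t,s_0)$. For $t>s_0$, the matrix $Z$ is invertible and $Z'Z^{-1}$ is symmetric. It follows that for $s_0<s<t$,
\[
Y(t,s)=Z(t)\Big(\int_s^t(Z^{\mathsf T}Z)^{-1}(r)\,dr\Big)Z(s)^{\mathsf T},
\]
since both sides solve the Jacobi equation in $t$ with the same data at $t=s$.

Let $\tau$ be a primitive of $|\det Z|^{-2/n}$. By Minkowski's determinant inequality, $\det^{1/n}$ is superadditive on positive definite matrices. Hence
\[
|\det Y(t,s)|^{1/n}\geq\frac{\tau(t)-\tau(s)}{\sqrt{\tau'(s)\tau'(t)}}.
\]
Given $f\geq0$ supported in $(s_0,\infty)$, define $F(\tau(s))=f(s)\tau'(s)^{-1/p'}$, and extend $F$ by zero. Then $\|F\|_{L^{p'}}=\|f\|_{L^{p'}}$. Since $\frac n{d+1}=\frac2p$, the Hardy--Littlewood--Sobolev inequality gives
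\[
\iint_{s<t}\frac{f(s)f(t)}{|\det Y(t,s)|^{\frac1{d+1}}}\,ds\,dt\leq\iint\frac{F(x)F(y)}{|x-y|^{2/p}}\,dx\,dy\lesssim\|f\|_{L^{p'}}^2.
\]
Take $f=\sum_ja_j\one_{[j,j+1/4]}$ and apply Lemma \ref{L:jacobi}(b).
\end{proof}

If $E(\rho)<(\log\lambda)^4$, the linearized flow along $\rho$ reaches size $\Lambda$ at one of the times $\pm E(\rho)$. In general, all of this growth could take place near that endpoint. The second lemma shows that a single near return forces it to be spread along the orbit.

\begin{lemma}\label{L:return}
Suppose $E:=E(\rho)<(\log\lambda)^4$. Put $\kappa:=E^{-1}\log\Lambda$, so that $\kappa\leq C_0$, and put $C_1:=16dC_0$. Assume there are $L\geq1$ and $s$ with $s,s+L\in[-E/2,E/2]$ and
\[
\dist(\chi_s\rho,\chi_{s+L}\rho)\leq\theta^{1/8}.
\]
Then for all $t_1,t_2\in[-E/2,E/2]$ with $t_2-t_1\geq C_1L/\kappa$,
\[
J(\chi_{t_1}\rho,t_2-t_1)\gtrsim e^{\kappa(t_2-t_1)/4}.
\]
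\end{lemma}

\begin{proof}
There is nothing to prove unless $C_1L/\kappa\leq E$, that is,
\begin{equation}\label{shortperiod}
e^{C_0L}\leq\Lambda^{1/(16d)}.
\end{equation}
Let $K=\lfloor E/L\rfloor$ and $\rho_j=\chi_{jL}\rho$. The map $\chi_{jL-s}$ sends $\chi_s\rho$ to $\rho_j$ and $\chi_{s+L}\rho$ to $\rho_{j+1}$. So Lemma \ref{L:flow} gives $\dist(\rho_j,\rho_{j+1})\leq2\Lambda^2\theta^{1/8}$ for $|j|\leq K$. Hence all $\rho_j$ with $|j|\leq K$ lie within $\Lambda^3\theta^{1/8}$ of $\rho$.

Work in a chart of the atlas which contains a ball of fixed size about $\rho$. For $-K\leq j<K$, let $A_j$ be the Jacobian matrix of $\chi_L$ at $\rho_j$, and let $A=A_0$. Lemma \ref{L:flow} gives $\|A_j-A\|\lesssim\Lambda^m\theta^{1/8}\leq\Lambda^{-10}$. For $-K\leq i\leq i+k\leq K$, the product $\Pi_{i,k}=A_{i+k-1}\cdots A_i$ has norm comparable to $\|d\chi_{kL}(\rho_i)\|$, which lies in $[1,\Lambda^2]$. Moreover,
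\[
\Pi_{i,k}-A^k=\sum_{l=0}^{k-1}\Pi_{i+l+1,\,k-l-1}(A_{i+l}-A)A^l.
\]
If $\|A^l\|\leq\Lambda^3$ for all $l<k$, the right side is $\mathcal{O}(K\Lambda^{-5})=o(1)$, and then $\|A^k\|\leq\Lambda^3$ as well. By induction on $k$,
\begin{equation}\label{powers}
\|A^k\|\approx\|d\chi_{kL}(\rho_i)\|,\qquad-K\leq i\leq i+k\leq K.
\end{equation}

Next we bound the spectral radius $r$ of $A$ from below. By \eqref{Edef}, we have $\|d\chi_{\pm E}(\rho)\|=\Lambda$ for one choice of sign. By \eqref{crude}, $\|d\chi_{-KL}(\rho)\|=\|d\chi_{KL}(\rho_{-K})\|$. So for either sign, \eqref{crude} and \eqref{powers} give
\[
\|A^K\|\gtrsim\Lambda e^{-C_0L}.
\]
On the other hand, $A$ is unitarily equivalent to the sum of a diagonal matrix of norm $r$ and a strictly upper triangular matrix of norm at most $2\|A\|$. These matrices have size $2d-1$. When the $K$th power of their sum is expanded, every product with more than $2d-2$ triangular factors vanishes. Since $\|A\|\lesssim e^{C_0L}$, we get
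\[
\|A^K\|\lesssim(Ke^{C_0L})^{2d-2}\max(1,r)^K.
\]
Comparing the two bounds and using \eqref{shortperiod}, we find $\max(1,r)^K\gtrsim\Lambda^{7/8}K^{-2d}$. As $K\leq(\log\lambda)^4$, this gives $r^K\geq\Lambda^{1/2}$ for large $\lambda$. Therefore $r\geq e^{\kappa L/2}$.

Finally, let $[iL,(i+k)L]$ be the largest interval with endpoints in $L\ZZ$ contained in $[t_1,t_2]$. Then $kL\geq t_2-t_1-2L$. By \eqref{crude}, \eqref{powers} and $\|A^k\|\geq r^k$,
\[
\|d\chi_{t_2-t_1}(\chi_{t_1}\rho)\|\gtrsim e^{-2C_0L}r^k\geq e^{\kappa(t_2-t_1)/2-3C_0L}\geq e^{\kappa(t_2-t_1)/4}.
\]
Lemma \ref{L:jacobi}(a) completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{T:global}}\label{SS:summation}

\subsubsection{Sorting by Ehrenfest time}
Let $T_*$ be the largest power of 2 not exceeding $1/h$. For $z\in X$, let $T(z)$ be the largest power of 2 not exceeding $\min(1/h,E(\rho_z)/100)$. Set $X_T=\{z:T(z)=T\}$, and consider only those $T$ for which $X_T$ is nonempty. Then $E(\rho_z)\geq100T$ on $X_T$. In addition, by \eqref{hrange},
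\begin{equation}\label{classT}
\log\lambda\lesssim E(\rho_z)<200T<(\log\lambda)^4\qquad\text{if }z\in X_T\text{ and }T<T_*.
\end{equation}
We will show that
\begin{equation}\label{classbound}
\|Qu\|_{L^p(X_T)}^2\lesssim\lambda^{2/p}\,\frac{W_T}T,\qquad
W_T:=\begin{cases}T^{1-2/p},&T=T_*,\\(T/\log\lambda)^{1-1/p},&T<T_*.\end{cases}
\end{equation}
For $T=T_*$ we have $(W_T/T)^{1/2}\approx h^{1/p}$. For $T<T_*$ we have
\[
(W_T/T)^{1/2}=(\log\lambda)^{-1/2}\Big(\frac{\log\lambda}T\Big)^{\frac1{2p}},
\]
and the sum of this over dyadic $T\gtrsim\log\lambda$ is $\mathcal{O}((\log\lambda)^{-1/2})$. So \eqref{classbound} implies the theorem.

Fix $T$, and let $G$ be supported in $X_T$ with $\|G\|_{L^{p'}(X)}=1$. Apply \eqref{fejer} with $F=Q^*G$. The term $k=0$ is acceptable by \eqref{Uzero} and \eqref{Qbounded}, since $W_T\gtrsim1$. By duality, it remains to prove
\begin{equation}\label{goal}
\sum_{k=1}^{T-1}|\langle QU_kQ^*G,G\rangle|\lesssim\lambda^{2/p}W_T.
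\end{equation}

\subsubsection{Flow boxes}
Let $R=\theta^{1/4}$, and let $\mathcal{T}(\rho,s,r)$ denote the $r$-neighborhood of $\{\chi_t\rho:|t|\leq s\}$. Choose a maximal family of disjoint tubes $\mathcal{T}(\rho_i,\frac12,R)$. By maximality, the tubes $\mathcal{T}(\rho_i,1,CR)$ cover $S^*M$ for some $C\geq1$. Partition $S^*M$ into Borel sets $B=B_i\subset\mathcal{T}(\rho_i,1,CR)$, and let $B^*$ be the $R$-neighborhood of $\bigcup_{|t|\leq1}\chi_tB$.

If $\rho\in B_i^*$, then both $B_i^*$ and $\mathcal{T}(\rho_i,\frac12,R)$ are contained in $\mathcal{T}(\rho,4,C'R)$. The last two tubes have volume $\approx R^{2d-2}$. Hence
\begin{equation}\label{boxes}
\text{the sets $B^*$ have bounded overlap, and }B^*\subset\mathcal{T}(\rho,4,C'R)\text{ for all }\rho\in B^*.
\end{equation}
For every integer $l$, the sets $\chi_lB$ again partition $S^*M$, and the sets $\chi_lB^*$ have the same overlap. Let $G_{B,l}$ and $\widetilde G_{B,l}$ be the restrictions of $G$ to $\{\rho_z\in\chi_lB\}$ and $\{\rho_z\in\chi_lB^*\}$ respectively. With $a_{B,l}:=\|\widetilde G_{B,l}\|_{L^{p'}}$, we have for each $l$
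\begin{equation}\label{mass}
\sum_BG_{B,l}=G,\qquad a_{B,l}\leq1,\qquad\sum_Ba_{B,l}^{p'}\lesssim1.
\end{equation}

Call $B$ \emph{active} if there are $z_B\in X_T$ and an integer $0\leq j_B<T$ with $\rho_{z_B}\in\chi_{j_B}B$. Fix such a choice and put $\gamma_B:=\chi_{-j_B}\rho_{z_B}\in B$. The points $\chi_t\gamma_B$ with $|t|\leq40T$ lie on the orbit of $\rho_{z_B}$, at times of modulus at most $E(\rho_{z_B})/2$. So Lemmas \ref{L:flow} and \ref{L:jacobi}(c) apply along this segment. If $B$ is not active, then $G_{B,j}=0$ for $0\leq j<T$.

Fix integers $0\leq j<T$ and $1\leq k<T$, and suppose $z'\in X_T$ satisfies $\rho_{z'}\in\chi_jB$. We make two observations.

First, by \eqref{boxes}, $\chi_{-j}\rho_{z'}$ is within $C'R$ of $\chi_s\gamma_B$ for some $|s|\leq4$. By Lemma \ref{L:flow}, $\rho_{z'}$ is then within $2C'\Lambda^2R\leq\theta^{1/8}$ of $\chi_{j+s}\gamma_B$. Lemma \ref{L:jacobi}(b),(c) and \eqref{kernelbound} give
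\begin{equation}\label{frozen}
|K_k(z,z')|\lesssim\lambda^{n/2}J(\chi_j\gamma_B,k)^{-1/2}\qquad\text{for all }z\in X.
\end{equation}

Second, suppose \eqref{kernelsupport} holds. By Lemma \ref{L:flow} along the orbit of $\rho_{z'}$, the point $\chi_{-j-k}\rho_z$ is within $2\Lambda^2\theta^{1/2}<R$ of $\chi_{t-k}\chi_{-j}\rho_{z'}$, which belongs to $\chi_{t-k}B$. Thus $K_k(z,z')$ is negligible unless $\rho_z\in\chi_{j+k}B^*$.

Since $\|G\|_{L^1(X)}\lesssim\theta^{-d}$, the second observation shows that up to negligible error,
\[
\langle QU_kQ^*G,G\rangle=\sum_{B\text{ active}}\langle QU_kQ^*G_{B,j},\widetilde G_{B,j+k}\rangle.
\]
The operator $QU_kQ^*$ is uniformly bounded on $L^2(X)$. On functions supported in $\{z'\in X_T:\rho_{z'}\in\chi_jB\}$, its $L^1\to L^\infty$ norm is controlled by \eqref{frozen}. Interpolation gives
\[
|\langle QU_kQ^*G_{B,j},\widetilde G_{B,j+k}\rangle|\lesssim\lambda^{2/p}J(\chi_j\gamma_B,k)^{-\frac1{d+1}}a_{B,j}\,a_{B,j+k}.
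\]
We now sum over $k$ and \emph{average} over $j$. Up to negligible error, the left side of \eqref{goal} is bounded by a constant times
\[
\frac{\lambda^{2/p}}T\sum_{B\text{ active}}\Sigma_B,\qquad\text{where}\quad\Sigma_B:=\sum_{0\leq j<l<2T}J(\chi_j\gamma_B,l-j)^{-\frac1{d+1}}a_{B,j}\,a_{B,l}.
\]
By \eqref{mass}, it is enough to prove that for each active $B$,
\begin{equation}\label{onebox}
\Sigma_B\lesssim W_T\sum_{0\leq l<2T}a_{B,l}^{p'}.
\end{equation}

\subsubsection{The estimate along one geodesic}
Write $a_l=a_{B,l}$ for $0\leq l<2T$, and set $a_l=0$ for other $l$. Lemma \ref{L:HLS} gives
\[
\Sigma_B\lesssim\Big(\sum_la_l^{p'}\Big)^{1-2/p}\sum_la_l^{p'}\leq(2T)^{1-2/p}\sum_la_l^{p'}.
\]
This proves \eqref{onebox} when $T=T_*$.

Now let $T<T_*$, and put $\kappa=\log\Lambda/E(\rho_{z_B})\leq C_0$. By \eqref{classT}, $\kappa\approx T^{-1}\log\lambda$, so $W_T\approx\kappa^{-(1-1/p)}$. Let $L$ be the least integer in $[10,2T)$ such that $B^*\cap\chi_LB^*\neq\emptyset$, and let $L=2T$ if there is none. If $\chi_lB^*$ meets $\chi_{l'}B^*$, then either $|l-l'|<10$ or $|l-l'|\geq L$. So as $l$ runs over $L$ consecutive integers, any given point lies in at most 10 of the sets $\chi_lB^*$. Since $\|G\|_{L^{p'}}=1$, we obtain for every interval $I$
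\begin{equation}\label{multiplicity}
\sum_{l\in I}a_l^{p'}\lesssim1+|I|/L.
\end{equation}
Set
\[
\Gamma:=2C_1(C_0/\kappa)^{1/p}\geq2C_1,\qquad T_1:=\Gamma L/\kappa\geq L.
\]
We split $\Sigma_B$ according to whether $l-j\leq T_1$ or $l-j>T_1$.

Each pair with $l-j\leq T_1$ lies in one of the intervals $I_i=[iT_1,(i+2)T_1)$, $i\in\ZZ$. By Lemma \ref{L:HLS} and \eqref{multiplicity}, these pairs contribute at most a constant times
\[
\sum_i\Big(\sum_{l\in I_i}a_l^{p'}\Big)^{2/p'}\lesssim(\Gamma/\kappa)^{1-2/p}\sum_la_l^{p'}\lesssim W_T\sum_la_l^{p'}.
\]
The last step uses $\kappa\leq C_0$ and $(1+\frac1p)(1-\frac2p)\leq1-\frac1p$.

If there are any pairs with $l-j>T_1$, then $L<2T$. So there is $\rho\in B^*$ with $\chi_L\rho\in B^*$. By \eqref{boxes}, there are $|s|,|s'|\leq4$ such that $\rho$ is within $C'R$ of $\chi_s\gamma_B$ and $\chi_L\rho$ is within $C'R$ of $\chi_{s'}\gamma_B$. Lemma \ref{L:flow} gives
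\[
\dist(\chi_{s'}\gamma_B,\chi_{L+s}\gamma_B)\leq3C'\Lambda^2R\leq\theta^{1/8}.
\]
This is a near return of the orbit of $\rho_{z_B}$, with period $L'=L+s-s'\in[2,2L]$. In view of \eqref{classT}, Lemma \ref{L:return} applies to $\rho_{z_B}$. Since $T_1\geq C_1L'/\kappa$, it yields
\[
J(\chi_j\gamma_B,l-j)^{-\frac1{d+1}}\lesssim e^{-c\kappa(l-j)}\qquad\text{for }l-j>T_1,
\]
with $c=\frac1{4(d+1)}$. By Young's inequality and $a_l\leq1$, these pairs contribute at most a constant times
\[
\kappa^{-1}e^{-c\kappa T_1}\sum_la_l^2\leq\kappa^{-1}e^{-c\Gamma}\sum_la_l^{p'}\lesssim\sum_la_l^{p'}.
\]
This proves \eqref{onebox}, and with it Theorem \ref{T:global}. \qed

\subsection{Finalizing the proof}\label{SS:final}
Let $\alpha:=\lambda^{n/4}\theta^{-d-1}$, and split $\Omega$ into
\[
A_+:=\{|\psi u|>\alpha\},\qquad A_-:=\{|\psi u|\leq\alpha\}.
\]
On $A_-$ we use the following local result, proved in \S\ref{S:decoupling}. It requires no geometric hypothesis.

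\begin{theorem}\label{T:local}
If $u$ is normalized with spectrum in $[\lambda,\lambda+1]$, then
\[
\|\psi u\|_{L^p(A_-)}^p\lesssim\|Qu\|_{L^p(X)}^p+\lambda^{1-\frac1{20n}}.
\]
\end{theorem}

Together with Theorem \ref{T:global}, this bounds $\|\psi u\|_{L^p(A_-)}$ by the right side of \eqref{mainbound}.

On $A_+$ we argue as in \cite{BHS}. Assume that $\mathcal{I}:=\|\psi u\|_{L^p(A_+)}$ is nonzero, and let $F=\mathcal{I}^{1-p}\one_{A_+}|\psi u|^{p-2}\psi u$. Then
\[
\langle u,\psi F\rangle=\mathcal{I},\qquad\|F\|_{L^{p'}}=1,\qquad\|F\|_{L^1}\leq\mathcal{I}/\alpha.
\]
Apply \eqref{fejer} to $\psi F$ with $T=\min(T_*,\lfloor(2C_0)^{-1}\log\Lambda\rfloor)$. By \eqref{Uzero} and Corollary \ref{C:kernel},
\[
\mathcal{I}^2\lesssim T^{-1}\lambda^{2/p}+\lambda^{n/2}\theta^{-2d}\alpha^{-2}\mathcal{I}^2=T^{-1}\lambda^{2/p}+\theta^2\mathcal{I}^2.
\]
For large $\lambda$ the last term can be absorbed, so $\mathcal{I}\lesssim\lambda^{1/p}(h^{1/2}+(\log\lambda)^{-1/2})$. Since $h^{1/2}\leq h^{1/p}$, this proves \eqref{mainbound}. Taking $h=(\log\lambda)^{-3}$ gives \eqref{mainefcn}.

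\section{Decoupling and transversal tubes}\label{S:decoupling}

It remains to prove Theorem \ref{T:local}. Inequalities of this type appear in \cite{BHS}, \cite{HS25}, \cite{Zh26}, where they rest on bilinear oscillatory integral estimates as in \cite{BS19}. Our cutoffs differ from the ones used there, so we include a proof. It follows the scheme of the refined Strichartz estimates in \cite{DGL17}, \cite{GIOW20}. For related arguments with variable coefficients, see \cite{BHiS20}, \cite{ILX22}, \cite{GWX25}.

\subsection{The decomposition and the key lemmas}
Let $\ell:=\lambda^{-1/8}$, a scale much finer than $\theta$. We have $u=U_{t_0}f$ for some $f$ with $\|f\|_{L^2}\leq1$. Up to a negligible kernel, $\psi U_{t_0}$ is the operator
\[
Sf(x):=\lambda^{n/2}\psi(x)\int e^{i\lambda\Theta_g(x,y)}a(x,y)f(y)\,dV_g(y).
\]
We restrict $f$ to the coordinate ball $\{|y|\leq2\}$, which does not change $Sf$, and regard it as a function on $\RR^d$. For $\tau=(y_\tau,\zeta_\tau)\in\ell\ZZ^d\times\ell\ZZ^d$ with $|y_\tau|\leq2$, put
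\[
f_\tau(y):=\beta\Big(\frac{y-y_\tau}\ell\Big)\,\beta\Big(\frac{\lambda^{-1}D-\zeta_\tau}\ell\Big)f(y),\qquad\mu_\tau:=\|f_\tau\|_{L^2}^2.
\]
Then $Sf=\sum_\tau Sf_\tau$ and $\sum_\tau\mu_\tau\lesssim1$. We discard those $\tau$ with $\mu_\tau=0$, and we write $\mu(\mathcal{F})=\sum_{\tau\in\mathcal{F}}\mu_\tau$.

Each $f_\tau$ is supported in a ball of radius $\mathcal{O}(\ell)$. Split $U_{t_0}$ into unit spectral bands, and apply \eqref{sogge} and the dual of \eqref{localL2} to those which meet $[\lambda/2,2\lambda]$. The other bands are negligible, and we get
\begin{equation}\label{onepiece}
\|Sf_\tau\|_{L^p}^p\lesssim\lambda\,(\ell\mu_\tau)^{p/2}.
\end{equation}

Let $q$ range over the cubes of a grid of sidelength $\ell$ which meet $\supp\psi$, and let $x_q$ be the center of $q$. With $C_2$ a large constant, write $\tau\sim q$ if
\[
r_1/2\leq\Theta_g(x_q,y_\tau)\leq1/2\qquad\text{and}\qquad|\zeta_\tau+d_y\Theta_g(x_q,y_\tau)|\leq C_2\ell.
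\]
If $\tau\not\sim q$, then $Sf_\tau$ is negligible on $3q$. Indeed, it vanishes there if the first condition fails. If only the second fails, write the multiplier in $f_\tau$ as a Fourier integral. The phase $\lambda\Theta_g(x,y)+y\cdot\xi$ then has $y$-gradient $\gtrsim\lambda\ell$, and each integration by parts gains $(\lambda\ell^2)^{-1}=\lambda^{-3/4}$. When $|\zeta_\tau|$ exceeds a large constant, the gradient is $\gtrsim\lambda|\zeta_\tau|$, so the sum of all such terms is negligible. We discard them, which leaves $\mathcal{O}(\ell^{-2d})$ indices.

For $\tau\sim q$, let $\xi_\tau(q):=d_x\Theta_g(x_q,y_\tau)$, a unit covector at $x_q$. Say that $\tau,\tau'$ are \emph{transversal at} $q$ if $\tau\sim q$, $\tau'\sim q$, and $|\xi_\tau(q)\pm\xi_{\tau'}(q)|\geq\theta$ for both signs.

\begin{lemma}\label{L:counting}
\textup{(a)} Given $q$ and a ball of radius $\ell$, there are $\mathcal{O}(\ell^{-1})$ indices $\tau\sim q$ with $\xi_\tau(q)$ in that ball.

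\textup{(b)} A given pair $\tau,\tau'$ is transversal at $\mathcal{O}(\theta^{-1})$ cubes.
\end{lemma}

\begin{proof}
In (a), the points $y_\tau$ lie within $\mathcal{O}(\ell)$ of one geodesic segment of length $\frac12$ issuing from $x_q$. Each $y_\tau$ allows $\mathcal{O}(1)$ values of $\zeta_\tau$.

For (b), suppose the pair is transversal at $q_0$. Every $q$ with $\tau\sim q$ lies within $\mathcal{O}(\ell)$ of the geodesic segment of length $\frac12$ which starts at $y_\tau$ and passes through $x_{q_0}$. The same holds for $\tau'$. In normal coordinates at $x_{q_0}$, these two segments lie on lines through the origin which meet at an angle $\gtrsim\theta$. Their $\mathcal{O}(\ell)$-neighborhoods therefore intersect in a set of volume $\mathcal{O}(\ell^d/\theta)$.
\end{proof}

\begin{lemma}\label{L:refined}
Let $\mathcal{F}$ be any set of indices $\tau\sim q$. Then, up to negligible error,
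\[
\Big\|\sum_{\tau\in\mathcal{F}}Sf_\tau\Big\|_{L^p(2q)}^p\lesssim\theta^{-1}\ell^{-p/2}\mu(\mathcal{F})^{2/n}\sum_{\tau\in\mathcal{F}}\mu_\tau^{-2/n}\|Sf_\tau\|_{L^p(3q)}^p.
\]
\end{lemma}

We postpone the proof of this lemma to \S\ref{SS:decouple}.

\begin{proof}[Proof of Theorem \ref{T:local}]
For $\nu\in\mathcal{N}$, let
\[
\mathcal{F}(q,\nu):=\{\tau\sim q:|\xi_\tau(q)-\nu|\leq d\theta\}.
\]
Up to negligible error, $Q_\nu u=\sum_\tau\beta_\nu(D)Sf_\tau$. The kernel of $\beta_\nu(D)$ is bounded in $L^1$, and its tail outside the ball of radius $\ell/2$ is negligible. So on $q$ we may drop all $\tau\not\sim q$. We may also drop the remaining $\tau\notin\mathcal{F}(q,\nu)$, by applying Lemma \ref{L:direction} to $e^{i\lambda\Theta_g(\cdot,y)}\psi\,a(\cdot,y)$ for each $y\in\supp f_\tau$. Hence, up to negligible error,
\[
\|Q_\nu u\|_{L^p(q)}\lesssim\Big\|\sum_{\tau\in\mathcal{F}(q,\nu)}Sf_\tau\Big\|_{L^p(2q)}.
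\]

Call $\nu$ \emph{light} at $q$ if $\mu(\mathcal{F}(q,\nu))\leq\ell^{1/4}$, and \emph{heavy} at $q$ otherwise. For fixed $q$, each $\tau$ belongs to $\mathcal{O}(1)$ of the families $\mathcal{F}(q,\nu)$. So Lemma \ref{L:refined} and \eqref{onepiece} give
\begin{equation}\label{light}
\begin{split}
\sum_q\sum_{\nu\text{ light at }q}\|Q_\nu u\|_{L^p(q)}^p&\lesssim1+\theta^{-1}\ell^{-\frac p2+\frac1{2n}}\sum_\tau\mu_\tau^{-2/n}\|Sf_\tau\|_{L^p}^p\\
&\lesssim\theta^{-1}\ell^{\frac1{2n}}\lambda.
\end{split}
\end{equation}

Call $q$ \emph{bad} if there are $\nu,\nu'$, both heavy at $q$, with $|\nu\pm\nu'|\geq3d\theta$ for both signs. In that case, the sum of $\mu_\tau\mu_{\tau'}$ over the pairs transversal at $q$ is at least $\ell^{1/2}$. Summing over $q$ and using Lemma \ref{L:counting}(b), we see that there are $\mathcal{O}(\theta^{-1}\ell^{-1/2})$ bad cubes. By \eqref{localL2}, $\int_q|u|^2\lesssim\ell$ for every $q$. Since $\alpha^{p-2}=\lambda\theta^{-4(d+1)/n}$, it follows that
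\begin{equation}\label{bad}
\sum_{q\text{ bad}}\int_{q\cap A_-}|\psi u|^p\leq\alpha^{p-2}\sum_{q\text{ bad}}\int_q|u|^2\lesssim\theta^{-m}\ell^{1/2}\lambda.
\end{equation}

If $q$ is not bad, then only $\mathcal{O}(1)$ values of $\nu$ are heavy at $q$. By \eqref{resolution} and H\"older's inequality, we have on $q$, up to negligible error,
\[
|\psi u|^p\lesssim\sum_{\nu\text{ heavy at }q}|Q_\nu u|^p+\theta^{-dp}\sum_{\nu\text{ light at }q}|Q_\nu u|^p.
\]
Integrate this, sum over such $q$, and use \eqref{light} and \eqref{bad}. The result is
\[
\|\psi u\|_{L^p(A_-)}^p\lesssim\|Qu\|_{L^p(X)}^p+\theta^{-m}\lambda^{1-\frac1{16n}},
\]
which proves the theorem when $\veps$ is small.
\end{proof}

\subsection{Decoupling on small cubes and the proof of Lemma \ref{L:refined}}\label{SS:decouple}
We use the $\ell^2$ decoupling theorem of Bourgain and Demeter \cite[Theorem 1.1]{BD15} in the following form. Let $\mathcal{E}\subset\RR^d$ be an ellipsoid with axes of length $\approx1$. Let $\{\xi_i\}$ be a finite family of points with $\mathcal{O}(1)$ members in each ball of radius $\ell$. Suppose that $\widehat{F_i}$ is supported where $\xi/\lambda$ is within $\mathcal{O}(\ell)$ of $\xi_i$ and within $\mathcal{O}(\ell^2)$ of $\mathcal{E}$. Then for every $\veps'>0$,
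\begin{equation}\label{BD}
\Big\|\sum_iF_i\Big\|_{L^p(\RR^d)}\lesssim_{\veps'}\ell^{-\veps'}\Big(\sum_i\|F_i\|_{L^p(\RR^d)}^2\Big)^{1/2}.
\end{equation}
We choose $\veps'$ so that $\ell^{-\veps'p}=\theta^{-1}$.

Cover $2q$ by the cubes $\Box$ of a grid of sidelength $\lambda^{-3/4}=(\lambda\ell^2)^{-1}$, with centers $x_\Box$. Let $\varphi_\Box(x)=\varphi(\lambda^{3/4}(x-x_\Box))$, where $\varphi\in\mathcal{S}(\RR^d)$ has compactly supported Fourier transform and $|\varphi|\geq1$ on $[-1,1]^d$.

Let $\tau\in\mathcal{F}$ and $y\in\supp f_\tau$. On the ball $|x-x_\Box|\leq\lambda^{-2/3}$, the function
\[
\psi(x)a(x,y)\exp\Big(i\lambda\big(\Theta_g(x,y)-d_x\Theta_g(x_\Box,y)\cdot x\big)\Big)
\]
has $x$-derivatives of order $j$ of size $\mathcal{O}(\lambda^{j/2})$. On that ball it therefore agrees with a Taylor polynomial at $x_\Box$ up to negligible error. Outside the ball, $\varphi_\Box$ is negligible and decays rapidly. So, up to an error negligible in $L^p$, the function $\varphi_\Box Sf_\tau$ is a superposition over $y\in\supp f_\tau$ of functions of the form
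\[
e^{i\lambda d_x\Theta_g(x_\Box,y)\cdot x}\,\varphi_\Box(x)\cdot(\text{polynomial in }x).
\]
Each of these has Fourier support within $\mathcal{O}(\lambda\ell^2)$ of $\lambda\,d_x\Theta_g(x_\Box,y)$. The covector $d_x\Theta_g(x_\Box,y)$ lies on the ellipsoid $\{|\xi|_{g(x_\Box)}=1\}$ and is within $\mathcal{O}(\ell)$ of $\xi_\tau(q)$.

By Lemma \ref{L:counting}(a), $\mathcal{F}$ splits into $\mathcal{O}(\ell^{-1})$ subfamilies to each of which \eqref{BD} applies. Using the Cauchy--Schwarz inequality over the subfamilies, and then H\"older's inequality, we obtain up to negligible error
\begin{align*}
\Big\|\sum_{\tau\in\mathcal{F}}Sf_\tau\Big\|_{L^p(\Box)}^p&\lesssim\theta^{-1}\ell^{-p/2}\Big(\sum_{\tau\in\mathcal{F}}\|\varphi_\Box Sf_\tau\|_{L^p}^2\Big)^{p/2}\\
&\leq\theta^{-1}\ell^{-p/2}\mu(\mathcal{F})^{2/n}\sum_{\tau\in\mathcal{F}}\mu_\tau^{-2/n}\|\varphi_\Box Sf_\tau\|_{L^p}^p.
\end{align*}
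Finally, sum over $\Box$. The function $\sum_\Box|\varphi_\Box|^p$ is bounded, and it is negligible outside $3q$. By \eqref{onepiece}, the part of the right side coming from outside $3q$ is negligible as well. This proves Lemma \ref{L:refined} and completes the proof of Theorem \ref{T:main}. \qed

\section{Other exponents and sharpness}\label{S:other}

We end with some consequences of \eqref{mainefcn} and a justification of the claims in Remark \ref{R:compare}. Here $p$ again denotes a general exponent.

\begin{corollary}\label{C:allp}
Suppose $(M,g)$ has no conjugate points and $\lambda\geq2$. Then, with a constant independent of $p\in[2,\infty]$,
\[
\|e_\lambda\|_{L^p(M)}\lesssim\frac{\lambda^{\delta(p,d)}}{(\log\lambda)^{\sigma(p,d)}},\qquad\sigma(p,d)=\min\Big\{\frac{d+1}2\Big(\frac12-\frac1p\Big),\frac12\Big\}.
\]
Moreover, $\|e_\lambda\|_{L^1(M)}\gtrsim\lambda^{-\frac{d-1}4}(\log\lambda)^{\frac{d+1}4}$.
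\end{corollary}

\begin{proof}
Bernstein's inequality gives
\begin{equation}\label{bernstein}
\|e_\lambda\|_{L^\infty}\lesssim\lambda^{d/p_c}\|e_\lambda\|_{L^{p_c}}.
\end{equation}
Since $\frac{d+1}{p_c}=\frac{d-1}2$, the case $p=\infty$ follows from \eqref{mainefcn}. H\"older's inequality between the exponents $2$, $p_c$ and $\infty$ gives the other upper bounds. It also gives $1\leq\|e_\lambda\|_{L^1}\|e_\lambda\|_{L^{p_c}}^{(d+1)/2}$, and hence the lower bound.
\end{proof}

For $2<p\leq p_c$, the exponent obtained in \cite{HS25} for nonpositive curvature, and in \cite{Zh26} without conjugate points, is $\frac{d-1}2(\frac12-\frac1p)$. Corollary \ref{C:allp} replaces $d-1$ by $d+1$ throughout this range. For $p>p_c$ it recovers the eigenfunction bounds of \cite{Be77}, \cite{HT15}, \cite{Bo17}, with a constant that stays bounded as $p\searrow p_c$.

\begin{remark}
On $\RR^d/2\pi\ZZ^d$, let $\lambda$ be an integer with $\lambda h\geq1$, and consider the standard Knapp example
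\[
u(x_1,x')=\sum_{k\in\ZZ^n,\ |k|^2\leq\lambda h}e^{i(\lambda x_1+k\cdot x')}.
\]
Its spectrum lies in $[\lambda,\lambda+h]$, and $\|u\|_{L^2}\approx(\lambda h)^{n/4}$. Also $|u|\gtrsim(\lambda h)^{n/2}$ when $|x'|\leq(\lambda h)^{-1/2}$. Hence $\|u\|_{L^{p_c}}\gtrsim(\lambda h)^{1/p_c}\|u\|_{L^2}$. So \eqref{mainbound} is sharp whenever its first term dominates, that is, for $h\geq(\log\lambda)^{-p_c/2}$.

As for the second term, suppose that $\|e_\lambda\|_{L^{p_c}}=o(\lambda^{1/p_c}(\log\lambda)^{-1/2})$ on some manifold. Then \eqref{bernstein} gives $\|e_\lambda\|_{L^\infty}=o(\lambda^{\frac{d-1}2}(\log\lambda)^{-1/2})$ there. As far as we know, the latter bound is open even for general closed hyperbolic surfaces.
\end{remark}

\end{document}
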